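\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\B{\mathbb B}
\def\Pb{\mathbb P}
\def\cE{\mathcal E}
\def\cU{\mathcal U}
\def\cT{\mathcal T}
\def\cQ{\mathcal Q}
\def\cS{\mathcal S}
\newcommand{\vol}{\operatorname{vol}}

\title{On the number of closed orbits of bounded length of random analytic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for almost every real analytic vector field on a closed manifold of any
dimension, the number of closed orbits of length at most $L$ is bounded by an exponential
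function of $L$. The field may have zeros, so the length of an orbit gives no a priori
control on its period. As a consequence, the zeta function of the gradient flow of an
analytic Morse one-form converges absolutely for almost every analytic metric. The proof
combines first moment estimates of Kac-Rice type with a dyadic use of the
Chern-Levine-Nirenberg inequality.\\

AMS subject classification: Primary: 37C27, 37C35. Secondary: 37C20, 37C30, 60G60.
\end{abstract}

\section{Introduction}
How fast the number of periodic orbits of a typical dynamical system can grow is an old
question. The answer decides whether dynamical zeta functions are functions or only formal
series, and it depends strongly on the meaning of the word typical.

For maps, Artin and Mazur \cite{am} proved that at most exponential growth holds on a dense
set. Kaloshin \cite{ka} showed that it is not generic in the sense of Baire. Arnold
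conjectured that it holds almost always, see \cite{ar}. This can fail when the measure lives
on a family with finitely many parameters, see Asaoka \cite{as}, Berger \cite{be} and the
recent preprint \cite{typ}. With infinitely many random parameters, that is, in the sense of
prevalence \cite{hsy}, Kaloshin and Hunt \cite{kh} obtained the stretched exponential bound
$\exp(Ck^{1+\delta})$ for the number of points of period $k$.

Results for vector fields are more recent. An Artin-Mazur theorem, with orbits counted by
their period, is proved in \cite{amv}. Morales, Rego and Wen \cite{mrw} obtained an
exponential bound on an open and dense set of star flows.

A closed orbit of a vector field can also be measured by its length. Unlike the period, the
length does not depend on the parametrization of time. For the gradient of a closed
one-form, the closely related action is the weight in the zeta function of Morse-Novikov
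theory, see Hutchings and Lee \cite{hl} and Pajitnov \cite{pa}. If the field has zeros,
counting by length is a different problem, because a short orbit can stay near a zero for an
arbitrarily long time. Near a homoclinic loop of a saddle-focus there can be infinitely many
hyperbolic closed orbits of bounded length, by a theorem of Shilnikov \cite{sh}. For
gradients, Burghelea and Haller \cite{bh} proved that on a $C^0$-dense set the zeta series
converges once the orbits, counted with signs, are grouped by homology class. They point out
that their method does not give convergence for the finer grouping by free homotopy class.

Here we establish the almost sure exponential bound for analytic vector fields, with orbits
counted by length and without signs. There are three ingredients. First, almost surely a
closed orbit with $m$ pieces cannot have too many long passages near the zeros. Second, almost
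surely closed orbits are non-degenerate, with a very weak explicit bound. Both facts come from
first moment estimates. For the second one we follow Kaloshin and Hunt \cite{kh} in separating
simple from non-simple almost periodic orbits and in perturbing by interpolation polynomials.
These facts only bound the period by $\exp(C\log^2 m)$, so a count that is exponential in the
period is not enough. The third ingredient is a count in which each passage costs only a
power of its duration, at each dyadic scale. As in \cite{amv}, closed orbits are written as
solutions of a holomorphic system with one block per piece of orbit. We treat a whole passage
as one piece, using Shilnikov's boundary value problem \cite{sstc}, and we join the pieces two
by two with the inequality of Chern, Levine and Nirenberg \cite{cln}.

We do not know whether the same bound by length is prevalent among $C^\infty$ vector fields.
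Analyticity is what makes the number of solutions of an equation polynomial in the logarithm
of their degeneracy, and our count depends on this.

Section 2 describes the model and states the results. Section 3 contains the proofs.

\section{Main Result}
Let $M$ be a closed real analytic manifold of dimension $n\geq2$. We embed it analytically in
the ball $\{|x|<1/2\}$ of some $\R^N$. Let $X_0,Y_1,\dots,Y_p$ be real analytic vector fields
on $M$ and let $0<\rho<1$. Denote by $Z_1,Z_2,\dots$ the fields
$$
\rho^{|\alpha|}x^\alpha Y_l,\qquad \alpha\in\N^N,\quad 1\leq l\leq p,
$$
listed by non-decreasing degree $|\alpha|$. Our random vector field is
\begin{equation}\label{e:model}
X_a=X_0+\sum_{j\geq1}a_jZ_j,\qquad a\in\Omega=[-1,1]^{\N},
\end{equation}
where the $a_j$ are independent and uniformly distributed.

A closed orbit is a non-constant periodic orbit, regarded as a subset of $M$. We denote by
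$N_X(L)$ the number of all closed orbits of $X$ of length at most $L$.

\begin{theorem}\label{t:main}
Assume that $Y_1,\dots,Y_p$ span every tangent space of $M$. Then, for every $X_0$, almost
surely there is a constant $C(a)<\infty$ such that
$$
N_{X_a}(L)\leq e^{C(a)L}\qquad\text{for all }L>0.
$$
\end{theorem}

One can take for the $Y_l$ small multiples of the tangential parts of the coordinate fields
of $\R^N$. The law of $X_a-X_0$ does not depend on $X_0$, so the conclusion is prevalent among
analytic vector fields. Since the length is at most a constant times the period, the count by
period satisfies a bound of the same form.

\subsection{Quantitative form}
The \emph{energy} of a closed orbit $x(\cdot)$ of least period $T$ is
$\int_0^T|X(x(t))|^2dt$. Let $\mathcal N_X(L)$ be the number of closed orbits of energy at
most $L$. Clearly
\begin{equation}\label{e:energy}
N_X(L)\leq\mathcal N_X(L\max|X|).
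\end{equation}
We call $a\in\Omega$ \emph{admissible} if the zeros of $X_a$ are hyperbolic and
$Y_1,\dots,Y_p$ span $T_xM$ whenever $X_a(x)\neq0$.

\begin{theorem}\label{t:quant}
Let $\Omega'\subset\Omega$ be a compact set of admissible parameters. There is a constant $C$
such that, for every $K\geq C$, the following holds for all $a\in\Omega'$ outside a set of
probability at most $e^{-K}$. All closed orbits of $X_a$ and all their iterates are
non-degenerate. For every $L\geq2$, those of energy at most $L$ have least period at most
$(KL)^{C\log L}$, and
$$
\mathcal N_{X_a}(L)\leq\exp\big(CL\log K+C\log^4K\big).
$$
\end{theorem}

In particular, if all parameters are admissible, $N_{X_a}(L)$ has finite moments of every
order, and the growth rate $h(a)=\limsup_L L^{-1}\log^+N_{X_a}(L)$ satisfies
$\Pb(h>u)\leq\exp(-e^{u/C})$ for large $u$.

\begin{remark}\rm
In general the growth rate has no deterministic bound. Suppose that $n=3$ and that $X_0$ has a
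homoclinic loop of a saddle-focus as in \cite{sh}. For each $k$, the return map along the loop
contains a horseshoe on $k$ symbols, which persists under small perturbations. Hence
$h(a)\geq c\log k$ with positive probability, where $c>0$ does not depend on $k$.
\end{remark}

\subsection{Gradients of closed one-forms}
Let $\omega$ be a closed analytic one-form on $M$ with non-degenerate zeros and let $g_0$ be an
analytic metric. Let $\sigma_1,\dots,\sigma_p$ be analytic sections that span $\mathrm{Sym}^2TM$
at every point. For small $\eps>0$ the formula
$$
g_a^{-1}=g_0^{-1}+\eps\sum_{\alpha,l}a_{\alpha,l}\,\rho^{|\alpha|}x^\alpha\sigma_l
$$
defines a random analytic metric. The action of a closed orbit $\Gamma$ of
$X_a=-g_a^{-1}\omega$ is $\mathcal A(\Gamma)=-\int_\Gamma\omega$. Let $\iota(\Gamma^k)$ be the
fixed point index of the $k$-th iterate of its Poincar\'e map.

\begin{corollary}\label{c:zeta}
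Almost surely the number of closed orbits of action at most $L$ grows at most exponentially,
$\iota(\Gamma^k)=\pm1$ for all $\Gamma$ and $k$, and the series
$$
\log\zeta(s)=\sum_\Gamma\sum_{k\geq1}\frac{\iota(\Gamma^k)}{k}\,e^{-sk\mathcal A(\Gamma)}
$$
converges absolutely on a right half-plane.
\end{corollary}

\section{Proof}
\subsection{Preliminaries}\label{s:prel}
Fix an admissible parameter $a^*$ and put $X^*=X_{a^*}$. Let $M_\C$ be a small complexification
of $M$ inside the unit ball of $\C^N$, on which $X_0$ and the $Y_l$ are holomorphic and bounded.
Let $\cE$ be the Banach space of real vector fields on $M$ with a bounded holomorphic extension
to $M_\C$. Since $\sum\|Z_j\|_\cE<\infty$, the map $a\mapsto X_a$ is continuous from $\Omega$
to $\cE$. We work in a small ball $\cU\subset\cE$ centered at $X^*$. The set $\Omega_0$ of those
$a$ for which $X_a$ lies in the concentric ball of half the radius is a neighborhood of $a^*$.

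The letter $C$ stands for large constants that may vary from line to line. They depend on the
model and on $a^*$, but not on $X\in\cU$, on the orbit, or on $K$. We always assume that $K$
exceeds a suitable constant of this kind. We write $\Phi^t$ for the flow of $X\in\cU$ and
$f=\Phi^1$. By Gronwall's inequality, if $S\geq1$ and $|t|\leq S$, the derivatives of
$\Phi^t(x)$ of order at most three with respect to $(X,t,x)$ are bounded by $e^{CS}$.

\medskip\noindent{\it Neighborhoods of the zeros.}
At each zero $c$ of $X^*$ take an analytic chart $x=(u,v)\in E^u_c\oplus E^s_c$ adapted to the
linear part $\Lambda$. Choose Euclidean norms and $\mu>0$ with
$\langle\Lambda u,u\rangle\geq2\mu|u|^2$ and $\langle\Lambda v,v\rangle\leq-2\mu|v|^2$.
The \emph{index} of $c$ is $k_c=\dim E_c^u$. Put
$$
B_c(r)=\{|u|\leq r,\ |v|\leq r\},\qquad B(r)=\bigcup_cB_c(r).
$$
Choose first $A\geq4$ large, then $r$ small, then $\cU$ small. The following standard facts then
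hold for all $X\in\cU$, see \cite[Chapters 2 and 3]{sstc}.

\begin{enumerate}
\item[(a)] The boxes $B_c(5Ar)$ are disjoint and contain no closed orbit, and $|X|\geq1/C$
outside $B(r)$. If $x=(u,v)\in B_c(r)$, then $\Phi^tx\in B_c(Ar)$ for $|t|\leq1$. If moreover
$f(x)\notin B_c(r)$, then $|u|\geq r/A$.

\item[(b)] The local unstable and stable manifolds in $B_c(5Ar)$ are graphs $v=h^u_X(u)$ and
$u=h^s_X(v)$ of $\frac14$-Lipschitz maps whose values at $0$ have norm at most $r/(10A)$.
On the first, $\frac d{dt}|u|\geq\mu|u|$ where $|u|\geq r/A$. On the second,
$\frac d{dt}|v|\leq-\mu|v|$ where $|v|\geq r/A$. Over the balls of radius $4r$, these maps are
$C^2$ jointly in $X$ and in the point, with bounded derivatives, and their derivative with
respect to $X$ in a direction $Y$ is at most $C\|Y\|_{C^1(B(2Ar))}$.

\item[(c)] For every integer $T\geq1$ and all complex $(u,v)$ with $|u|,|v|\leq4r$, there is a
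unique orbit $x_i=(u_i,v_i)$, $0\leq i\leq T$, of $f$ in the complex box of radius $4r$ with
$v_0=v$ and $u_T=u$. It depends holomorphically on $(u,v)$. For real $(u,v)\in B_c(r)$,
$$
|u_0-h^s_X(v_0)|+|v_T-h^u_X(u_T)|\leq Ce^{-\mu T}.
$$
\end{enumerate}
Fact (c) is Shilnikov's boundary value problem. One solves the $v$ equations forwards and the
$u$ equations backwards, which gives a contraction in the supremum norm, uniformly in $T$.

\medskip\noindent{\it Sections.}
Let $R$ be the complement of the interior of $B(3Ar)$. It is compact and the $Y_l$ span the
tangent space at each of its points. By (a), every closed orbit leaves $B(4Ar)$. After
shrinking $\cU$, we can therefore choose finitely many analytic charts contained in $R$, in which
$X^*=\partial_1$, and in each of them a closed disc $\Sigma\subset\{0\}\times\R^{n-1}$, such that
every closed orbit of every $X\in\cU$ meets one of these discs. We call them \emph{sections}.
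There is $t_0>0$ such that an orbit starting at a point $x$ of a section remains in the chart
for $|t|\leq2t_0$, and
\begin{equation}\label{e:speed}
|\Phi^tx-\Phi^{t'}x|\geq|t-t'|/C\qquad\text{for }|t|,|t'|\leq2t_0.
\end{equation}
If $x\in\Sigma$ and $\Phi^tx$ lies in the chart of $\Sigma$, we set
$$
P(x,t)=\Pi_x\,D\Phi^t(x)\big|_{\{0\}\times\R^{n-1}},
$$
where $\Pi_x$ is the projection onto $\{0\}\times\R^{n-1}$ along $X(x)$. When $\Phi^tx=x$, this
is the derivative of the Poincar\'e map.

\medskip\noindent{\it Flow boxes.}
For $X\in\cU$ and $x^*\in R$ there are analytic coordinates $(s,y)\in\R\times\R^{n-1}$ centered
at $x^*$ in which $X=\partial_s$. By compactness they can be chosen holomorphic, with uniform
bounds, on complex neighborhoods of uniform size. Let
$$
\cQ(x^*)=\{|s|<r_0,\ |y|<r_0\}.
$$
The constant $r_0$ is small compared with this size and with $t_0$, and such that the closure of
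$\cQ(x^*)$ does not meet $B(2Ar)$. An orbit segment with endpoints outside $\cQ(x^*)$ meets it
in a finite number of \emph{crossings}. Each crossing lasts $2r_0$ and has constant $y$.

\subsection{A first moment estimate}
The next lemma is a quantitative form of Bulinskaya's lemma, see \cite[Chapter 6]{aw}. As for
the Kac-Rice formula, one bounds the density of a random map at a fixed point and then sums over
the points.

Let $\Psi(X,\theta)\in\R^q$ be a $C^2$ map on an open subset of the product of $\cE$ with a
Euclidean space, where $q\leq n^2$, and let $H\geq2$. We say that $(a,\theta)$ is
\emph{$H$-regular} if the following two conditions hold.
\begin{itemize}
\item $\Psi$ is defined on the ball of radius $1/H$ around $(X_a,\theta)$, and its first and
second derivatives are bounded by $H$ there.
\item Every unit vector of $\R^q$ equals $\partial_X\Psi(X_a,\theta)[Y]$ for some
$Y=\sum_{j\leq H}b_jZ_j$ with $\sum|b_j|\leq H$.
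\end{itemize}

\begin{lemma}\label{l:first}
Let $0<\gamma\leq H^{-C}$, let $\Theta$ be a set with a $\gamma$-net of at most $H\gamma^{-k}$
points, and let $\cS\subset\R^q$. The probability that $(a,\theta)$ is $H$-regular and
$\Psi(X_a,\theta)\in\cS$ for some $\theta\in\Theta$ is at most
$$
H^C\gamma^{-k}\vol(\cS'),
$$
where $\cS'$ is the closed $H\gamma$-neighborhood of $\cS$.
\end{lemma}
\begin{proof}
At an $H$-regular pair, the $q$ singular values of the matrix $(\partial\Psi/\partial a_j)_{j\leq H}$
are at least $1/H$. By the Cauchy-Binet formula, there is a set $J$ of $q$ indices $j\leq H$
whose minor is at least $H^{-2q}$ in absolute value. If $\Psi(X_a,\theta)\in\cS$ and $\theta'$
is a point of the net within $\gamma$ of $\theta$, then $\Psi(X_a,\theta')\in\cS'$.

Fix $J$, $\theta'$ and the coordinates $a_j$, $j\notin J$. Divide $[-1,1]^J$ into cubes of side
$H^{-C}$. If a cube contains a parameter as above, the bound on second derivatives shows that
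$a\mapsto\Psi(X_a,\theta')$ is injective on it, with Jacobian at least $H^{-2q}/2$. By the change
of variables formula, these parameters fill a volume at most $2H^{2q}\vol(\cS')$ in that cube.
It remains to sum over the cubes, integrate the other coordinates, and sum over $J$ and $\theta'$.
\end{proof}

To check regularity we need analytic perturbations that act on a single crossing of a flow box.

\begin{lemma}\label{l:pert}
Let $X\in\cU$ and consider an orbit segment $\Phi^tx$, $0\leq t\leq T$, with
$x^*=\Phi^{t^*}x\in R$. Assume that its endpoints lie outside $\cQ=\cQ(x^*)$. Assume also that,
besides the crossing through $x^*$, it has at most $m$ crossings, all with $|y|\geq\eps$, where
$\eps\leq1$. Let $D$ be an integer with
$$
D\geq C\big(1+T+m\log(2/\eps)\big).
$$
Then there is a linear map $w\mapsto Y=\sum_{j\leq e^{CD}}b_jZ_j$, defined on affine maps
$w:\R^{n-1}\to\R^n$, such that for $\|w\|\leq1$:
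\begin{enumerate}
\item $\sum|b_j|\leq e^{CD}$ and $\|Y\|_{C^1(M\setminus\cQ)}\leq e^{-D}$;
\item up to an error $e^{-D}$, the map $x'\mapsto\partial_X\Phi^T(x')[Y]$ has the same $1$-jet at
$x$ as
$$
x'\mapsto D\Phi^{T-t^*}(\Phi^{t^*}x')\,w\big(y(\Phi^{t^*}x')\big),
$$
where the values of $w$ are read as tangent vectors in the coordinates $(s,y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y_i$ be the positions of the other crossings. For an integer constant $C_1$ chosen below, put
$$
Q(y)=\prod_i\Big(1-\frac{|y|^2}{|y_i|^2}\Big)^2,\quad
G(z)=\big(1-|z-x^*|^2\big)^{C_1D},\quad
\overline G(y)=\int_{-r_0}^{r_0}G(s,y)\,ds.
$$
Here $G$ is a polynomial on $\R^N$ with $0\leq G\leq1$ on $M$. We have $Q(y)=1+O(|y|^2)$, and the
$1$-jet of $Q$ vanishes at each $y_i$. Since $\overline G(0)\geq1/(C\sqrt D)$ and
$|\nabla\overline G(0)|\leq CD$, there is a unique affine map $\tilde w$ such that
$\overline G\tilde w$ and $w$ have the same $1$-jet at $0$, and $\|\tilde w\|\leq CD^2$.

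Near $x^*$ write $Q(y)\tilde w(y)=\sum_lg_lY_l$, with $g_l$ linear in $w$. Using an analytic
tubular retraction, we extend the $g_l$ holomorphically to a ball of $\C^N$ with center $x^*$ and
uniform radius $r_1$. There they are bounded by $C(C/\eps)^{4m}D^2\leq e^D$. We may assume that
$r_0$ was chosen so that $\cQ$ lies in the ball of radius $r_1/10$. Let $p_l$ be the Taylor
polynomial of $g_l$ of degree $4D$ at $x^*$. By Cauchy's estimates,
$\|p_l-g_l\|_{C^1(\cQ)}\leq e^{-4D}$, and the sum of the absolute values of the coefficients of
$p_l$ is at most $e^{C_2D}$, where $C_2$ does not depend on $C_1$. Define
$$
Y=G\sum_lp_lY_l.
$$
The polynomials $Gp_l$ have degree at most $CD$, so $Y$ has the required form and
$\sum|b_j|\leq e^{CD}$. The distance from $x^*$ to $M\setminus\cQ$ is bounded below. Hence, if
$C_1$ is large,
$$
\|Y\|_{C^1(M\setminus\cQ)}\leq e^{-3D},\qquad \|Y-GQ\tilde w\|_{C^1(\cQ)}\leq e^{-3D}.
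$$
This proves 1. For 2 we use the formula
$$
\partial_X\Phi^T(x')[Y]=\int_0^TD\Phi^{T-t}(\Phi^tx')\,Y(\Phi^tx')\,dt.
$$
Its $1$-jet at $x$ depends linearly on the $1$-jets of $Y$ along the segment, with coefficients at
most $e^{C(1+T)}$. The times $|t-t^*|\geq r_0$ thus contribute $O(e^{-2D})$. At the remaining
times we can replace $Y$ by $GQ\tilde w$, with an error of the same size. In the flow box the flow
is a translation. So, with $(s',y')=\Phi^{t^*}x'$, what is left is $D\Phi^{T-t^*}(\Phi^{t^*}x')$
applied to
$$
Q(y')\tilde w(y')\int_{-r_0}^{r_0}G(s'+s,y')\,ds.
$$
At the origin, the value and the $y'$-derivative of this expression are those of $w$. Its
$s'$-derivative is a difference of two boundary values of $GQ\tilde w$, which are $O(e^{-3D})$.
\end{proof}

\subsection{Duration of the passages near the zeros}
A \emph{passage} at $c$ of duration $T\geq1$ is an orbit $x_0,\dots,x_T$ of $f$ in $B_c(r)$ with
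$f(x_T)\notin B_c(r)$. We call $x_0$ its entry, $x_T$ its exit and $k_c$ its index. By (a),
$k_c\geq1$.

\begin{proposition}\label{p:miss}
For all $a\in\Omega_0$ outside a set of probability at most $e^{-K}$, the following holds. Let $z$
be the exit of a passage at $c$ of duration $T$, and let $z'=\Phi^tz$, $t>0$, be the entry of a
passage at $c'$ of duration $T'$. Assume that $k_c\leq k_{c'}$ and that between $z$ and $z'$ the
orbit spends a time at most $m$ outside $B(Ar)$, where $m\geq1$ is an integer. Then
$$
\min(T,T')\leq CKm(t+1).
$$
\end{proposition}
\begin{proof}
Let $\Theta=\{\theta\in E_c^u:|\theta|=r/A\}$ and $\xi(\theta)=(\theta,h^u_X(\theta))$. On
$B_{c'}(4r)$ put $\psi(u,v)=u-h^s_X(v)$. For an integer $S\geq1$ define
$$
\Psi(X,\theta)=\psi\big(\Phi^S\xi(\theta)\big)\in E^u_{c'},\qquad\gamma=e^{-3KmS}.
$$
Let $\mathcal B(m,S)$ be the set of $a\in\Omega_0$ for which there is $\theta\in\Theta$ such that
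the segment $\Phi^s\xi(\theta)$, $0\leq s\leq S$, spends a time at most $m$ outside $B(2Ar)$, ends
in $B_{c'}(3r)$, and satisfies $|\Psi(X_a,\theta)|\leq\gamma$.

\medskip\noindent{\it Step 1:} Such a pair $(a,\theta)$ is $e^{CmS}$-regular.

Until it first leaves $B_c(3Ar)$, the segment lies on the local unstable manifold with
$|u|\geq r/A$. There $|u-h^s_X(v)|\geq r/(2A)$ by (b). So the segment reaches $R$, even if
$c'=c$. Let $x^*$ be the first point where it does, at time $t^*$. By (b), $|u|$ decreases at a
definite rate along the backward orbit of $x^*$ until it falls below $r/A$, and it stays below
afterwards. Therefore
\begin{equation}\label{e:back}
|\Phi^{-s}x^*-x^*|\geq1/C\qquad\text{for all }s\geq r_0.
\end{equation}
The segment crosses $\cQ(x^*)$ at most $Cm$ times. Any other crossing contains a point
$\Phi^sx^*=(0,y)$ with $2r_0\leq|s|\leq S$. If $s<0$, then $|y|\geq1/C$ by \eqref{e:back}. If
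$s>0$, we apply $\Phi^{-s}$ and get $|x^*-\Phi^{-s}x^*|\leq e^{CS}|y|$. In both cases
$|y|\geq e^{-CS}$.

We apply Lemma \ref{l:pert} with constant $w$ and with $D$ a large multiple of $mS$. By (b), the
variations of $h^u_X$ and $h^s_X$ are $O(e^{-D})$, so
$$
\partial_X\Psi[Y]=D\psi\;D\Phi^{S-t^*}(x^*)\,w+O(e^{CS-D}|w|).
$$
The main term has a right inverse of norm at most $e^{CS}$. For our choice of $D$, so does the
whole linear map. This gives the claim.

\medskip\noindent{\it Step 2:} Probability.

The sphere $\Theta$ has dimension $k_c-1$. Lemma \ref{l:first} gives
$$
\Pb(\mathcal B(m,S))\leq e^{CmS}\gamma^{k_{c'}-k_c+1}\leq e^{-2KmS}.
$$
The union of these sets over $m$, $S$, $c$ and $c'$ has probability at most $e^{-K}$.

\medskip\noindent{\it Step 3:} Conclusion.

By (a) and (c), $z$ is within $Ce^{-\mu T}$ of a point of the local unstable manifold with
$r/A\leq|u|\leq r$. By (b), this point is $\Phi^{t'}\xi(\theta)$ with $\theta\in\Theta$ and
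$0\leq t'\leq C$. Also, $z'$ is within $Ce^{-\mu T'}$ of the part of the local stable manifold of
$c'$ contained in $B_{c'}(r)$, which is forward invariant. Let $S=\lceil t+t'\rceil$. Up to an
error $e^{CS-\mu\min(T,T')}$, the orbit of $\xi(\theta)$ follows that of $z$ during $[t',t'+t]$
and stays on this stable manifold during $[t'+t,S]$. If $\min(T,T')$ exceeded a large multiple of
$KmS$, then $a$ would belong to $\mathcal B(m,S)$.
\end{proof}

We now cut a closed orbit into pieces. Let $T$ be its least period, choose a point $x$ of the
orbit on a section, and put $\cT=\lceil T\rceil$. Consider the points
$x,f(x),\dots,f^{\cT}(x)$. By (a), the first and the last lie outside $B(r)$. Each maximal run of
at least two consecutive points in a box $B_c(r)$ is a passage. The remaining unit time intervals
are called \emph{short pieces}. We obtain $m$ consecutive pieces, of durations $T_1,\dots,T_m$,
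with $\sum T_i=\cT$.

Two passages are never adjacent. A short piece has an endpoint outside $B(r)$, so its energy is at
least $1/C$. Thus an orbit of energy at most $L$, where $L\geq2$, has
\begin{equation}\label{e:m}
m\leq CL.
\end{equation}

\begin{lemma}\label{l:comb}
Under the conclusion of Proposition \ref{p:miss}, every closed orbit satisfies
$$
\sum_{i=1}^m\log^2T_i\leq Cm\log^2K,\qquad\log\cT\leq C\log(2m)\log(Km).
$$
\end{lemma}
\begin{proof}
Extend the sequence of pieces periodically to $i\in\Z$. Call a pair $i<j$ \emph{rising} if both
pieces are passages and the index of the first is at most that of the second. By (a), the orbit
stays in $B(Ar)$ during a passage. So Proposition \ref{p:miss} gives, for every rising pair,
\begin{equation}\label{e:rising}
\min(T_i,T_j)\leq C_3K(j-i)^2\max_{i<l<j}T_l.
\end{equation}
Let $\phi(d)\geq1$ be the least upper bound for $\min(T_i,T_j)$ over the rising pairs with
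$j-i\leq d$, with $\phi(d)=1$ if there are none. In particular $\phi(1)=1$. Among $d+1$
consecutive pieces, those of duration larger than $\phi(d)$ are passages with strictly decreasing
indices. Hence
\begin{equation}\label{e:few}
\text{among $d+1$ consecutive pieces, at most $n$ have }T_l>\phi(d).
\end{equation}

Put $\lambda=4C_3Kd^2$. We claim that $\phi(2d)\leq\lambda^{2n+1}\phi(d)$. Otherwise there is a
rising pair with $j-i\leq2d$ and $\min(T_i,T_j)>\lambda^{2n+1}\phi(d)$. By \eqref{e:few}, at most
$2n$ of the durations $T_i,\dots,T_j$ exceed $\phi(d)$. So one of the intervals
$(\lambda^e\phi(d),\lambda^{e+1}\phi(d)]$, $0\leq e\leq2n$, contains none of them. List the pieces
from $i$ to $j$ whose duration lies above this interval. The list starts with $i$ and ends with
$j$, so two consecutive members form a rising pair. All pieces between these two have duration at
most $\lambda^e\phi(d)$. This contradicts \eqref{e:rising}.

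By induction, $\log\phi(2^s)\leq Cs(s+\log K)$. If $i$ is a passage, the pair $(i,i+m)$ is rising.
Thus $T_i\leq\phi(m)$ for all $i$, which gives the bound on $\cT$. Finally, by \eqref{e:few},
$$
\sum_{i=1}^m\log^2T_i\leq\sum_{s:\,2^s<m}n\lceil m2^{-s}\rceil\log^2\phi(2^{s+1})
\leq Cm\log^2K.\qedhere
$$
\end{proof}

\subsection{Non-degeneracy of the closed orbits}
\begin{proposition}\label{p:nondeg}
For all $a\in\Omega_0$ outside a set of probability at most $e^{-K}$, the following holds. If
$S\geq2$ is an integer, $x$ lies on a section and $\Phi^Tx=x$ with $0<T\leq S$, then
$$
|\det(P(x,T)-I)|\geq\exp\big(-(KS)^{C\log S}\big).
$$
\end{proposition}
\begin{proof}
Put $\ell_j=(KS^2)^{j+1}$ for $j\geq0$. For integers $j\geq1$ and $1\leq\nu\leq S/t_0$, let
$\mathcal B(S,j,\nu)$ be the set of $a\in\Omega_0$ for which there are a point $x$ on a section
$\Sigma$ and a time $t\in[2t_0,S]$ such that
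\begin{gather}
|\Phi^tx-x|\leq e^{-\ell_j},\qquad|\det(P(x,t)^\nu-I)|\leq e^{-\ell_j/2},\label{e:bad}\\
|\Phi^{t'}x-x|\geq e^{-2\ell_{j-1}}\quad\text{for all }t'\in[t_0,t-t_0].\label{e:simple}
\end{gather}

\noindent{\it Step 1:} Probability.

Consider $\Psi(X,x,t)=(\Phi^tx-x,\,P(x,t))$ in the chart of $\Sigma$, with $(x,t)$ in the
$n$-dimensional set $\Theta=\Sigma\times[2t_0,S]$. Suppose that \eqref{e:bad} and \eqref{e:simple}
hold, and let $x^*=\Phi^{t_0}x$. By \eqref{e:speed}, both endpoints of the segment lie outside
$\cQ(x^*)$, and there is only one crossing during $[0,2t_0]$. Any other crossing contains a point
$\Phi^{t'+t_0}x=(0,y)$ with $t'\in[t_0,t-t_0]$. By \eqref{e:simple}, it has
$|y|\geq e^{-2\ell_{j-1}}/C$. There are at most $CS$ crossings, so Lemma \ref{l:pert} applies with
$D$ a large multiple of $S\ell_{j-1}$.

The map $x'\mapsto y(\Phi^{t_0}x')$ is a local diffeomorphism of $\Sigma$ with bounded distortion.
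Hence the main term in Lemma \ref{l:pert} realizes any unit $1$-jet along $\Sigma$ with
$\|w\|\leq e^{CS}$. The error terms, including the variation of $\Pi_x$, are
$O(e^{CS-D}\|w\|)$. It follows that $(a,(x,t))$ is $H$-regular with $H=e^{CS\ell_{j-1}}$.

We use Lemma \ref{l:first} with $\gamma=e^{-\ell_j}$. By \eqref{e:bad}, we may take a set $\cS$
whose neighborhood $\cS'$ is contained in
$$
\big\{(z,P):\ |z|\leq CH\gamma,\ \|P\|\leq e^{CS},\ |\det(P^\nu-I)|\leq2\gamma^{1/2}\big\}.
$$
Indeed, moving $P$ by $H\gamma$ changes the determinant by at most
$e^{CS^2}H\gamma\leq\gamma^{1/2}$. On each line $P+sI$, the determinant is a monic polynomial in
$s$ of degree $\nu(n-1)\leq CS$. It is at most $2\gamma^{1/2}$ only within distance
$2\gamma^{1/(CS)}$ of a root. So $\vol(\cS')\leq H^C\gamma^{n+1/(CS)}$ and
$$
\Pb(\mathcal B(S,j,\nu))\leq H^C\gamma^{1/(CS)}
\leq\exp\big(CS\ell_{j-1}-KS\ell_{j-1}/C\big)\leq e^{-S\ell_{j-1}}.
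$$
The sum over $S$, $j$ and $\nu$ is at most $e^{-K}$. From now on $a$ lies in none of these sets.

\medskip\noindent{\it Step 2:} Reduction to a simple orbit.

Let $x$ and $T$ be as in the statement. The function
$$
\delta(t)=\max_s|\Phi^{s+t}x-\Phi^sx|
$$
is even and subadditive on $\R/T\Z$. It satisfies $\delta(t)\leq C|t|$ and
$\delta(t)\leq e^{CS}|\Phi^tx-x|$. By \eqref{e:speed}, $\delta(t)\geq|t|/C$ for $|t|\leq2t_0$.

Let $J\leq C\log S$ be an integer with $2^{J-1}>S/t_0$. We consider pairs $(\nu,j)$ of positive
integers such that
\begin{equation}\label{e:inv}
t:=T/\nu>2t_0,\qquad\delta(t)\leq e^{-\ell_j}.
\end{equation}
The pair $(1,J)$ is one of them. Suppose that $(\nu,j)$ satisfies \eqref{e:inv} and that
\eqref{e:simple} fails at some $t'$. Then $\delta(t')\leq e^{CS-2\ell_{j-1}}$. By Dirichlet's
theorem there are integers $p'$ and $1\leq q'\leq CS$ with $|q't'-p'T|\leq t_0$. Thus
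$$
|q't'-p'T|\leq C\delta(q't')\leq Cq'\delta(t').
$$
So $t''=p'T/q'$ lies strictly between $0$ and $t$, and $\delta(t'')\leq C\delta(t')$. The subgroup
of $\R/T\Z$ generated by $t$ and $t''$ has order $\nu'$ with $2\nu\leq\nu'\leq\nu q'\leq CS^2$. On
this subgroup
$$
\delta\leq\nu\delta(t)+q'\delta(t'')\leq e^{-\ell_{j-1}}.
$$
Its generator $T/\nu'$ exceeds $2t_0$, since otherwise $\delta(T/\nu')\geq1/(CS^2)$. Therefore
$(\nu',j-1)$ satisfies \eqref{e:inv}.

At each repetition $\nu$ at least doubles, and $\nu<S/(2t_0)$. So the process stops at a pair with
$j\geq1$ that satisfies both \eqref{e:inv} and \eqref{e:simple}.

\medskip\noindent{\it Step 3:} Conclusion.

The points $\Phi^{it}x$, $0\leq i\leq\nu$, are within $\nu e^{-\ell_j}$ of $x$. By the chain rule,
$D\Phi^T(x)=(D\Phi^t(x))^\nu+O(e^{CS^2-\ell_j})$ in the chart. Moreover
$D\Phi^t(x)X(x)=X(\Phi^tx)=X(x)+O(e^{-\ell_j})$. Projecting along $X(x)$, we obtain
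$$
P(x,T)=P(x,t)^\nu+O(e^{CS^2-\ell_j}).
$$
If $|\det(P(x,T)-I)|\leq e^{-\ell_J}$, then \eqref{e:bad} holds and $a\in\mathcal B(S,j,\nu)$,
which we have excluded. Since $\ell_J\leq(KS)^{C\log S}$, the proposition follows.
\end{proof}

\subsection{Counting the closed orbits}
This subsection is deterministic. Let $\B_\varrho$ be the open ball of radius $\varrho$ in $\C^n$.
The volume of a complex manifold is taken in its own dimension, and in dimension zero it is the
number of points. The next lemma is the Chern-Levine-Nirenberg argument \cite{cln}, read as a bound
on the mean volume of a level set at a random level.

\begin{lemma}\label{l:cln}
Let $1\leq\varrho\leq2$ and $0<\eta,\gamma\leq1/2$. Let $V$ be a closed complex submanifold of
$\B_\varrho^k$ of dimension $2n$. Let $F:V\to\C^q$ be holomorphic, with $q\leq2n$ and with
components bounded by $1$. There is a regular value $y$ of $F$ with $\max|y_i|\leq\gamma$ such that
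$$
\vol\big(F^{-1}(y)\cap\B_{\varrho-\eta}^k\big)\leq C\big(k\eta^{-2}\log(1/\gamma)\big)^q\vol(V).
$$
\end{lemma}
\begin{proof}
Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\kappa=dd^c|\zeta|^2$. The functions
$\varphi_i=\log(1+|F_i|^2/\gamma^2)$ are smooth and plurisubharmonic, and
$0\leq\varphi_i\leq3\log(1/\gamma)$. Let $\chi$ be a product of radial cutoffs, with compact support
in some $\B_{\varrho'}^k\subset\B_\varrho^k$ and equal to $1$ on $\B^k_{\varrho'-\eta/q}$, such that
$dd^c\chi\leq Ck\eta^{-2}\kappa$. If $\sigma$ is a wedge product of $2n-1$ forms taken among $\kappa$
and the $dd^c\varphi_l$, Stokes' formula gives
$$
\int_V\chi\,dd^c\varphi_i\wedge\sigma=\int_V\varphi_i\,dd^c\chi\wedge\sigma
\leq Ck\eta^{-2}\log(1/\gamma)\int_{V\cap\B^k_{\varrho'}}\kappa\wedge\sigma.
$$
Using this $q$ times, we get
$$
\int_{V\cap\B^k_{\varrho-\eta}}dd^c\varphi_1\wedge\dots\wedge dd^c\varphi_q\wedge\kappa^{2n-q}
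\leq C\big(k\eta^{-2}\log(1/\gamma)\big)^q\vol(V).
$$
The form $dd^c\varphi_i$ is the pull-back by $F_i$ of the probability measure on $\C$ with density
$\gamma^2/(\pi(\gamma^2+|y|^2)^2)$. By integration along the fibers, the left-hand side is a constant
times the expectation of $\vol(F^{-1}(y)\cap\B^k_{\varrho-\eta})$, for independent $y_i$ with this
density. The event $\max|y_i|\leq\gamma$ has probability $2^{-q}$, and almost every value is regular.
\end{proof}

A \emph{cell} is a pair of holomorphic maps $\alpha,\beta:\B_3\to M_\C$ which give the start and the
end of a piece of orbit. We use three kinds of cells.
\begin{itemize}
\item For a short piece, $\alpha$ is a local parametrization of $M$ and $\beta=f\circ\alpha$.
\item For a passage at $c$ of duration $T$, we identify $\B_3$ with a small ball of data $(u,v)$ in
(c), centered in $B_c(r)$. We put $\alpha=x_0$ and $\beta=x_T$.
\item For closing the orbit, we identify $\B_3$ with a small complex ball of pairs $(\tau,x)$,
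centered in $[0,1]\times\Sigma$ for some section $\Sigma$. We put $\alpha=\Phi^\tau x$ and $\beta=x$.
\end{itemize}
By Cauchy's estimates, the maps in (c) have derivatives bounded uniformly in $T$ on the box of radius
$2r$. We can thus fix at most $C$ cells of each kind and duration with two properties. The unit balls
$\B_1$ account for all the real pieces. And whenever two images of cells meet, their union lies in one
chart of a fixed finite holomorphic atlas, where it has diameter at most $1$.

In these charts the first and second derivatives of $\alpha$ and $\beta$ are bounded by $C$ on $\B_3$.
For a cell of one of the first two kinds and of duration $T$ we also have
\begin{equation}\label{e:inverse}
\|(D\alpha)^{-1}\|\leq e^{CT}\qquad\text{on }\B_3.
\end{equation}
Indeed, for a passage, the data $(u_T,v_0)$ are recovered from $x_0$ by iterating $f$ exactly $T$ times
inside the box.

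To a closed orbit, cut into pieces as above, we assign cells $(\alpha_i,\beta_i)$, $0\leq i\leq m$, and
real points $\zeta_i\in\B_1$. For $i\geq1$ they describe the $i$-th piece. For $i=0$ they describe the
closing pair $(\cT-T,x)$. We call the sequence of cells the \emph{itinerary} of the orbit. With indices
modulo $m+1$, and in charts that depend only on the itinerary, the point
$\zeta=(\zeta_0,\dots,\zeta_m)$ solves
\begin{equation}\label{e:system}
F_i(\zeta):=\alpha_{i+1}(\zeta_{i+1})-\beta_i(\zeta_i)=0,\qquad0\leq i\leq m.
\end{equation}
Different orbits with the same itinerary give different solutions.

Fix an itinerary. For an interval of integers $I\subset[1,m]$ put $\cT_I=\sum_{i\in I}T_i$ and
$$
W_I(\varrho)=\{(\zeta_i)_{i\in I}\in\B_\varrho^{|I|}:\ F_i=0\text{ whenever }i,i+1\in I\}.
$$
By \eqref{e:inverse}, this is a closed complex submanifold of dimension $n$. Let
$\varrho_j=1+2^{-j}$ and $J=\lceil\log_2m\rceil$.

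\begin{lemma}\label{l:vol}
If $\sum_i\log^2T_i\leq Cm\log^2K$, then $\vol W_{[1,m]}(\varrho_J)\leq K^{Cm}$.
\end{lemma}
\begin{proof}
The blocks of level $j$ are the non-empty sets $((l-1)2^j,l2^j]\cap[1,m]$. For such a block put
$v_j(I)=\vol W_I(\varrho_j)$. We have $v_0(I)\leq C$. If a block of level $j\geq1$ is also a block of
level $j-1$, then $v_j(I)\leq v_{j-1}(I)$. Otherwise it is the union of two consecutive blocks $I'$ and
$I''$ of level $j-1$, and we claim that
\begin{equation}\label{e:merge}
v_j(I)\leq(2^j\cT_I)^C\,v_{j-1}(I')\,v_{j-1}(I'').
\end{equation}

Let $l$ be the last element of $I'$. Put $\eta=2^{-j-1}$ and $\gamma=\eta e^{-C_4\cT_I}$, with $C_4$
large. Apply Lemma \ref{l:cln} to the map $F_l$ on
$V=W_{I'}(\varrho_{j-1})\times W_{I''}(\varrho_{j-1})$. It gives a value $y$ with $|y|\leq n\gamma$ such
that the volume of
$$
V_y=V\cap\{F_l=y\}\cap\B^{|I|}_{\varrho_j+\eta}
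$$
is bounded by the right-hand side of \eqref{e:merge}.

To return to the level $0$, define a holomorphic vector field $\Xi$ on $\B_3^{|I|}$ by $\Xi_i=0$ for
$i\leq l$ and
$$
\Xi_{l+1}=(D\alpha_{l+1})^{-1}y,\qquad\Xi_{i+1}=(D\alpha_{i+1})^{-1}D\beta_i\,\Xi_i\quad(i>l).
$$
Then $dF_l(\Xi)=y$, and $dF_i(\Xi)=0$ for the other $i$ with $i,i+1\in I$. By \eqref{e:inverse} and
Cauchy's estimates, the $C^1$ norm of $\Xi$ on $\B_2^{|I|}$ is at most $e^{C\cT_I}\gamma$. This is at
most $\eta/2$ if $C_4$ is large. Hence the time-one map of $\Xi$ embeds $W_I(\varrho_j)$ into $V_y$ and
changes lengths by a factor at most $2$. This proves \eqref{e:merge}.

For $j\leq J$ there are at most $3m2^{-j}$ blocks of level $j$, and $\cT_I\leq2^j\max_IT_i$. By the
Cauchy-Schwarz inequality,
$$
\sum_{I\text{ of level }j}\log(2^j\cT_I)
\leq6jm2^{-j}+(3m2^{-j})^{1/2}\Big(\sum_i\log^2T_i\Big)^{1/2}.
$$
The sum over $j$ is at most $Cm\log K$. The lemma follows by iterating \eqref{e:merge}.
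\end{proof}

\begin{lemma}\label{l:count}
Let $0<\Delta\leq1$. The number of closed orbits with the given itinerary and with
$|\det(P(x,T)-I)|\geq\Delta$ is at most
$$
\big(2\cT+\log(1/\Delta)\big)^C\,\vol W_{[1,m]}(\varrho_J).
$$
\end{lemma}
\begin{proof}
Let $\mathbf F=(F_0,\dots,F_m)$ and let $\zeta$ be the solution of \eqref{e:system} given by such an
orbit. We first show that
\begin{equation}\label{e:DF}
\|D\mathbf F(\zeta)^{-1}\|\leq e^{C\cT}/\Delta.
\end{equation}
Suppose that $D\mathbf F(\zeta)\dot\zeta=b$, and let $(\dot\tau,\dot x)$ correspond to $\dot\zeta_0$. By
\eqref{e:inverse}, the equations with $i=0,\dots,m-1$ determine $\dot\zeta_1,\dots,\dot\zeta_m$ in turn.
They give $|\dot\zeta_i|\leq e^{C\cT}(|\dot x|+|b|)$ and
$$
D\beta_m\dot\zeta_m=D\Phi^{\cT}(x)\dot x+O(e^{C\cT}|b|).
$$
We insert this in the last equation and apply $D\Phi^{T-\cT}$. The result is
$$
D\Phi^T(x)\dot x-\dot x-\dot\tau X(x)=O(e^{C\cT}|b|).
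$$
Projection along $X(x)$ gives $(P(x,T)-I)\dot x=O(e^{C\cT}|b|)$. This bounds $\dot x$, then $\dot\tau$,
and \eqref{e:DF} follows.

Let $\eta=2^{-J-1}\geq1/(4m)$ and $\gamma=e^{-C_5\cT}\Delta^2$, with $C_5$ large. By \eqref{e:DF} and the
inverse function theorem, $\mathbf F$ has a holomorphic inverse branch that sends $0$ to $\zeta$. It is
defined on the polydisc of radius $2\gamma$ and takes values in $\B_{1+\eta}^{m+1}$. Branches that come
from different solutions differ at every point, because the set where two inverse branches agree is open
and closed.

Now consider the map $(F_0,F_m)$ on the $2n$-dimensional manifold
$\B_{\varrho_J}\times W_{[1,m]}(\varrho_J)$. By what we have just seen, every value in the closed polydisc
of radius $\gamma$ has at least as many preimages in $\B^{m+1}_{\varrho_J-\eta}$ as there are orbits to
count. Lemma \ref{l:cln} with $q=2n$ finishes the proof, since $m\leq\cT$.
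\end{proof}

\subsection{End of the proofs}
\begin{proof}[Proof of Theorem \ref{t:quant}]
Finitely many neighborhoods $\Omega_0$ cover $\Omega'$. After replacing $K$ by $2K$, it is enough to treat
a parameter $a\in\Omega_0$ for which the conclusions of Propositions \ref{p:miss} and \ref{p:nondeg} hold.
In Proposition \ref{p:nondeg} the time $T$ is any period, so all iterates of all closed orbits are
non-degenerate.

Consider the closed orbits of energy at most $L$. By \eqref{e:m} and Lemma \ref{l:comb}, they have
$m\leq CL$ pieces and $\cT\leq S$, where $S\geq2$ is an integer with $\log S\leq C\log L\,\log(KL)$. This is
the bound on the period.

By Lemma \ref{l:comb} and the Cauchy-Schwarz inequality, $\prod T_i\leq K^{Cm}$. The number of sequences
$(T_1,\dots,T_m)$ with this property is at most
$$
K^{2Cm}\sum_{T_1,\dots,T_m\geq1}\prod_iT_i^{-2}\leq2^mK^{2Cm}.
$$
For each of them there are at most $C^{m+1}$ choices of cells. So at most $K^{CL}$ itineraries occur.

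By Proposition \ref{p:nondeg}, Lemma \ref{l:count} applies to all these orbits with
$\log(1/\Delta)=(KS)^{C\log S}$. Together with Lemma \ref{l:vol}, it shows that each itinerary carries at most
$$
K^{CL}(KS)^{C\log S}\leq K^{CL}\exp\big(C\log^4(KL)\big)
$$
closed orbits. Since $\log^4(KL)\leq C(L+\log^4K)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The fields $Z_j$ of degree at most one span the $1$-jets of vector fields at every point of $M$. The
$1$-jets of non-hyperbolic zeros form a finite union of submanifolds of codimension at least $n+1$. Fix the
coefficients of higher degree. By the parametric transversality theorem, for almost every choice of the
remaining ones all zeros of $X_a$ are hyperbolic. Thus almost every $a$ is admissible.

The admissible parameters form an open subset of $\Omega$, hence a countable union of compact sets. By
Theorem \ref{t:quant}, almost every $a$ satisfies its conclusion for some finite $K$ and $C$. With
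\eqref{e:energy}, this gives the required bound for large $L$. The lengths of the closed orbits of $X_a$ are
bounded below by \eqref{e:speed}, so the bound holds for all $L>0$ after increasing $C(a)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:zeta}]
The field $X_a=-g_a^{-1}\omega$ has the form \eqref{e:model} with $Y_l=-\eps\sigma_l\omega$. These fields span
$T_xM$ whenever $\omega_x\neq0$. At a zero of $\omega$, the linear part of $X_a$ is the product of a negative
definite matrix and a non-degenerate symmetric matrix, so its eigenvalues are real and non-zero. Thus every
parameter is admissible. The action equals $\int|X_a|^2_{g_a}dt$, which is comparable to the energy and is
bounded below. By Theorem \ref{t:quant}, almost surely all the indices are $\pm1$ and the number of closed
orbits of action at most $L$ is at most $e^{C(a)L}$. The series therefore converges absolutely for
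$\operatorname{Re}s>C(a)$.
\end{proof}

\end{document}
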